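# Finite subsets of CAT(0) spaces: undecidability and the octahedron comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov asked for a description of the finite metric spaces that embed isometrically in CAT(0) spaces. We prove that no effective description exists: embeddability is undecidable, even for a fixed number of points. For large $n$, the set of embeddable $n$-point metrics is not definable in any o-minimal structure. On the positive side, we prove that every CAT(0) space satisfies the six-point octahedron comparison, answering a question of Lebedeva and Petrunin.

## 1. Introduction

CAT(0) spaces are assumed complete, and embeddings are isometric. Let $\mathcal K_n$ be the set of arrays $(d(x_i,x_j)^2)_{i,j\le n}$, where $x_1,\dots,x_n$ lie in a CAT(0) space. Gromov's problem [G1, 1.19₊], [G2, §15] is to describe $\mathcal K_n$. The best previous results are the following.

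- For $n=4$ (Gromov [G2]) and $n=5$ (Toyoda [T1]), $\mathcal K_n$ is cut out by the weighted quadruple inequalities. Lebedeva and Petrunin [LP1] showed that the target can then be taken to be a finite Euclidean simplicial complex.
- Andoni, Naor and Neiman [ANN] showed that $\mathcal K_n$ is always cut out by linear inequalities in the squared distances, and gave a large family of valid inequalities. Eskenazis, Mendel and Naor [EMN] proved sharp metric cotype inequalities.
- For $n=6$ the quadruple inequalities are insufficient (Lebedeva, see [AKP]). Toyoda [T2] found the first explicit six-point inequalities that do not follow from them.
- Toyoda's inequalities follow from the *octahedron comparison*. Lebedeva and Petrunin asked whether this comparison holds in all CAT(0) spaces [LP1], and proved it for products of trees [LP2].

Our main result is that Gromov's problem has no effective solution.

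**Theorem A.** *Fix $n\ge1471$. No algorithm decides whether a given $n$-point metric space with integer squared distances embeds in a CAT(0) space.*

**Theorem B.** *For $n\ge155$, the set $\mathcal K_n$ is not definable in any o-minimal expansion of the real field. In particular, it is not semialgebraic.*

Thus $\mathcal K_n$ cannot be described by finitely many polynomially parametrized families of inequalities, such as those in [T1, T2], nor by finitely many graph comparisons. Allowing exponentials, logarithms and quantifiers over real numbers does not help. The polyhedral part of the five-point theorem also fails in general.

**Corollary C.** *Some finite subset of a CAT(0) space embeds in no finite piecewise Euclidean CAT(0) simplicial complex.*

For six points we prove a positive result.

**Theorem D (octahedron comparison).** *For any points $x_0,x_1,y_0,y_1,z_0,z_1$ in a CAT(0) space, there are six corresponding points in Hilbert space for which the three distances $x_0x_1$, $y_0y_1$, $z_0z_1$ are not smaller and the other twelve are not larger.*

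We do not settle whether this comparison is sufficient for embedding six points. The numbers 1471 and 155 are not optimized.

The idea behind Theorems A and B is that finitely many distances can force flat convex sets, and hence infinitely many further points. We arrange these flats in cycles, so that going around a cycle applies a matrix. Convexity of the distance to one extra point then constrains all products of the matrices. Conversely, when these constraints hold, we realize the distances using a twisted Hilbert bundle over the cone on a graph. Cones on graphs of large girth were used by Gromov [G2] and Kondo [K]. The proof of Theorem D, in Section 7, is independent of Sections 3–6.

## 2. Preliminaries

Products and rescaling show that $\mathcal K_n$ is a convex cone. We use the following standard facts, in which $X$ is a CAT(0) space.

**(F1)** If $\varphi$ embeds a convex subset of a Hilbert space in $X$, then $x\mapsto d(w,\varphi(x))^2-|y-x|^2$ is convex, for every $w\in X$ and every vector $y$. This restates the CAT(0) inequality.

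**(F2)** If the distances from one vertex of a triangle in $X$ to all points of the opposite side equal those in the comparison triangle, then the triangle spans a flat Euclidean triangle. This combines the first variation formula and the flat triangle lemma [BH, II.3.6, II.2.9].

**(F3)** Gluing two CAT($\kappa$) spaces along isometric complete convex subsets gives a CAT($\kappa$) space [BH, II.11.1]. The Euclidean cone over a complete CAT(1) space is CAT(0) [BH, II.3.14].

Put $S=\{0,\pm e_1,\dots,\pm e_m\}\subset\mathbb R^m$ and $Q=\operatorname{conv}S$. We repeatedly use the following observation.

**(V)** A convex function $f$ on $Q$ that vanishes on $S$ vanishes identically. Indeed, $f\le0$ and $f(x)+f(-x)\ge0$.

**Lemma 1.** *Give $\mathbb R^m$ any Euclidean metric. Every embedding $\varphi:S\to X$ extends to an embedding of $Q$.*

*Proof.* First, if $C$ is convex and $e$ is a point, every embedding of $C\cup\{e\}$ extends to the convex hull. To see this, map each segment $[e,a]$, $a\in C$, to the corresponding geodesic. Any two such segments lie in a triangle that is flat by (F2), the collinear case being trivial. So the map is well defined and preserves distances.

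Now suppose that $\varphi$ has been extended to an embedding of $Q_j=\operatorname{conv}\{0,\pm e_1,\dots,\pm e_j\}$, and put $e=e_{j+1}$. By (F1) and (V), $\varphi$ is isometric on $Q_j\cup\{\pm e\}$. Extend it to $C=\operatorname{conv}(Q_j\cup\{e\})$.

For $a\in Q_j$, the distances from $\varphi(a)$ to $\varphi(-e),\varphi(0),\varphi(e)$ are Euclidean. By (F1), (V) and (F2), the triangle $\varphi(-e),\varphi(e),\varphi(a)$ is flat. Hence $\varphi$ is isometric on $C\cup\{-e\}$, and so extends to $Q_{j+1}$. ∎

**Lemma 2.** *Let $\Gamma$ act isometrically on a complete geodesic CAT(1) space $\widetilde\Sigma$. Suppose that orbits meet bounded sets in finite sets, and that $d(\sigma,\gamma\sigma)\ge2\pi$ for all $\sigma$ and all $\gamma\ne1$. Then $\widetilde\Sigma/\Gamma$ is complete and CAT(1), and the projection preserves distances that are at most $\pi$.*

*Proof.* The last claim follows from the triangle inequality, and it implies completeness. The quotient is geodesic because distances between orbits are attained. A triangle of perimeter less than $2\pi$ in the quotient lifts to a closed triangle, by the displacement bound. The projection is isometric on this lift. ∎

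## 3. Encoding matrices by distances

Fix $1\le k\le5$ and $1\le m\le7$. A *system* consists of real $m\times m$ matrices $M_1,\dots,M_k$ with $M_iQ\subset Q$ and a linear form $\xi$ with $|\xi|\le1$ on $Q$. Call it *nonpositive* if
$$\xi(M_{i_r}\cdots M_{i_1}e_1)\le0\qquad\text{for all }r\ge0\text{ and all }i_1,\dots,i_r.$$

**The graph.** Take $k$ directed cycles of length 10 that share one vertex $s$ and are otherwise disjoint. Add a vertex $t$ and an arc $s\to t$. Call these $9k+2$ vertices *main*. Label the first arc of the $i$-th cycle by $M_i$, and all other arcs by the identity.

For each of the $10k+1$ arcs $a\to c$, add a new vertex $q$, the *auxiliary vertex* of that arc, and join it to $c$ by an undirected edge. The resulting graph $G$ has $19k+3$ vertices and girth 10.

Let $T$ be the universal covering tree of $G$, with the lifted arcs and labels, and let $\Gamma$ be the deck group.

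**The vectors.** Let
$$H=\ell_2(\text{main vertices of }T)\otimes(\mathbb R\oplus\mathbb R^m),$$
with the permutation action of $\Gamma$. For a main vertex $b$ of $T$, and for the auxiliary vertex $q$ of an arc $a\to c$ labelled $M$, define for $x\in Q$
$$v_b(x)=\delta_b\otimes(1,x),\quad r_b=100;\qquad v_q(x)=3v_c(Mx/3)-2v_a(x),\quad r_q=200.$$
These affine maps are $\Gamma$-equivariant. Since $|v_b|\le\sqrt2$ and $|v_q|\le\sqrt{18}$ on $Q$, every vertex $b$, main or auxiliary, satisfies
$$|v_b(x)|\le r_b/40,\qquad |v_b(x)-v_b(x')|\ge|x-x'|.\tag{1}$$

Put $\theta=\arccos(3/4)=0.7227\ldots$, so that $4\theta<\pi$ and $\cos2\theta=1/8$. Along a simple path of length at most 4 in $T$, assign to the vertices $b$ unit vectors $\mathbf b\in\mathbb R^2$, rotating by $\theta$ at each step. Put
$$y_b(x)=(r_b\mathbf b,v_b(x)),\qquad \rho_b(x)=|y_b(x)|.$$
For vertices at distance $j\le4$, define
$$E_{bb'}(x,x')=|y_b(x)-y_{b'}(x')|^2=r_b^2+r_{b'}^2-2r_br_{b'}\cos j\theta+|v_b(x)-v_{b'}(x')|^2.$$
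By equivariance and the girth bound, $\rho$ and $E$ descend to $G$.

On the path $a,c,q$ associated with an arc labelled $M$, we have $\mathbf a+\mathbf q=\frac32\mathbf c$. Therefore
$$y_c(Mx/3)=\tfrac23y_a(x)+\tfrac13y_q(x).\tag{2}$$

**The distances.** For $b\in V(G)$ and $x\in S$, set
$$u_b(x)=\begin{cases}1+\xi(x)&\text{if }b=t,\\ 3&\text{if }b\text{ is the auxiliary vertex of }s\to t,\\ 1&\text{if }b\text{ lies on a cycle},\ x\ne0,\ (b,x)\ne(s,e_1),\\ 0&\text{otherwise.}\end{cases}$$
Our index set is $(V(G)\times S)\cup\{p\}$. It has
$$N=(19k+3)(2m+1)+1\le1471$$
elements. Call $(b,x),(b',x')$ *near* if $b,b'$ are at graph distance at most 4, and *far* otherwise. Put $R=100$. A symmetric array $D$ with zero diagonal is *associated* with the system if
$$\begin{aligned}
D((b,x),(b',x'))&=E_{bb'}(x,x')&&\text{for near pairs},\\
D((b,x),(b',x'))&\in(\rho_b(x)+\rho_{b'}(x'))^2+[-10^{-8},0]&&\text{for far pairs},\\
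D(p,(b,x))&=R^2+\rho_b(x)^2+u_b(x).
\end{aligned}$$
The tolerance for far pairs serves only to permit rational entries.

**Proposition 3.** *An associated array belongs to $\mathcal K_N$ if and only if the system is nonpositive.*

## 4. Embeddability implies nonpositivity

Suppose that points $\varphi_b(x)$ and $p$ in a CAT(0) space realize $D$. By Lemma 1, each $\varphi_b$ extends to $Q$, isometrically for the metric pulled back by $y_b$.

If $b,b'$ are at distance at most 4, then
$$d(\varphi_b(x),\varphi_{b'}(x'))^2-E_{bb'}(x,x')$$
is convex in each variable and vanishes on $S\times S$. Applying (V) twice shows that it vanishes on $Q\times Q$. By (2), it follows that $\varphi_c(Mx/3)$ lies one third of the way along the geodesic from $\varphi_a(x)$ to $\varphi_q(x)$.

Define
$$U_b(x)=d(p,\varphi_b(x))^2-R^2-\rho_b(x)^2.$$
This function is convex on $Q$ and equals $u_b$ on $S$. Applying (F1) to the geodesic just described gives
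$$U_c(Mx/3)\le\tfrac23U_a(x)+\tfrac13U_q(x)\qquad(x\in Q).\tag{3}$$

For an arc of a cycle, $U_q\le0$ on $Q$. Following the $i$-th cycle, we conclude that $U_s(x)\le0$ implies $U_s(3^{-10}M_ix)\le0$. Since $U_s(e_1)=0$,
$$U_s(3^{-10r}M_{i_r}\cdots M_{i_1}e_1)\le0$$
for every word.

For the arc $s\to t$ we have $U_q\le3$, and $U_t=1+\xi$ by (V). So (3) gives $\xi\le2U_s$ on $Q$. Hence the system is nonpositive.

## 5. Nonpositivity implies embeddability

### Step 1. A twisted cone

Put $H'=\mathbb R\oplus H$, with $\Gamma$ acting trivially on $\mathbb R$, and regard $H$ as a subspace. For each edge $ab$ of $T$, consider the closed convex cone
$$P_{ab}=\{(\alpha\mathbf a+\beta\mathbf b,h):\ \alpha,\beta\ge0,\ h\in H',\ |h|\le(\alpha+\beta)/4\}.$$
At each vertex $a$, glue the adjacent cones along their common face $\{(\alpha\mathbf a,h):|h|\le\alpha/4\}$. Call the resulting length space $W$. The group $\Gamma$ acts on $W$ isometrically, through its actions on both $T$ and $H'$.

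The space $W$ is the Euclidean cone over the space $\widetilde\Sigma$ obtained by gluing the unit spheres of the $P_{ab}$. These are closed convex subsets of open Hilbert hemispheres, glued along closed convex subsets in the pattern of a tree. Thus the union over any finite subtree is isometrically embedded, and is CAT(1) by (F3).

Give the edges of $T$ length $\theta$, and project $(z,h)\in\widetilde\Sigma$ to the direction of $z$, which is a point of $T$. Since $|z|\ge(\alpha+\beta)\cos(\theta/2)$, we have $|h|\le|z|/3$. Hence $|z|>0.9$ on $\widetilde\Sigma$, and
$$\text{distance in }\widetilde\Sigma\ \ge\ 0.9\cdot\text{distance between the projections in }T.\tag{4}$$
In particular, bounded sets lie over finite subtrees, so $\widetilde\Sigma$ is complete and CAT(1). Every nontrivial element of $\Gamma$ moves every point by at least $0.9\cdot10\theta>2\pi$. By Lemma 2, $\Sigma=\widetilde\Sigma/\Gamma$ is CAT(1). Therefore
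$$X_0=\operatorname{Cone}(\Sigma)=W/\Gamma$$
is CAT(0). Denote its apex by $o$. The points $y_b(x)$, $x\in S$, descend to *marked points* of $X_0$ indexed by $V(G)\times S$. We compute their distances.

*Near pairs.* Lift $b,b'$ to the ends of a path of length at most 4, and unfold the cones over this path into $\mathbb R^2\oplus H'$. Unfolding is 1-Lipschitz, so the squared distance in $W$ is at least $E_{bb'}(x,x')$.

Consider a point $(z,h)=(1-\tau)y_b(x)+\tau y_{b'}(x')$ of the straight segment, and put $r=(1-\tau)r_b+\tau r_{b'}$. Projection to the bisector gives $|z|\ge r\cos2\theta=r/8$, while (1) gives $|h|\le r/40$. So $|h|\le|z|/4\le(\alpha+\beta)/4$, and the segment stays in the unfolded cones. The squared distance in $W$ therefore equals $E_{bb'}(x,x')$. The segment misses the apex, so its angular length is less than $\pi$. By Lemma 2 the distance is the same in $X_0$.

*Far pairs.* By (4), their directions in $\Sigma$ are at distance at least $0.9\cdot5\theta>\pi+0.1$. Their distance in $X_0$ is therefore $\rho_b(x)+\rho_{b'}(x')$.

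### Step 2. An invariant family of linear functionals

For $\zeta\in H$, write $\zeta_b(x)=\langle\zeta,v_b(x)\rangle$. Specifying $\zeta$ amounts to choosing a square-summable family of affine functions $\zeta_b$ at the main vertices of $T$. At the auxiliary vertex of an arc $a\to c$ labelled $M$, we then have
$$\zeta_q(x)=3\zeta_c(Mx/3)-2\zeta_a(x).\tag{5}$$
We lift the numbers $u_b(x)$ to $T$.

**Lemma 4.** *If the system is nonpositive, there is a $\Gamma$-invariant family $\mathcal F\subset H$ of vectors of norm at most $R/2$ such that, for each $b\in V(T)$ and $x\in S$:*

- *if $u_b(x)=0$, then $\zeta_b(x)\le0$ for all $\zeta\in\mathcal F$;*
- *if $u_b(x)>0$, then one member of $\mathcal F$ has $\zeta_b(x)=u_b(x)$, and all others have $\zeta_b(x)\le u_b(x)/2$.*

*Proof.* Each $\zeta$ is first defined on a subtree $Z$ of main vertices, called its *core*. There are two types.

*Type I.* Take a lift $b$ of a cycle vertex and $e\in S$ with $u_b(e)=1$. Put $Z=\{b\}$ and $\zeta_b(x)=2\langle x,e\rangle-1$.

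*Type II.* Take a lift $\tilde t$ of $t$. Let $Z$ consist of $\tilde t$ and all vertices having a directed path to $\tilde t$. Put $\zeta_{\tilde t}=1+\xi$. If the path from $a$ to $\tilde t$ has successive labels $L_1,\dots,L_j$, where $j\ge1$, put
$$\zeta_a(x)=2^{-j}\xi(L_j\cdots L_1x).$$

Both types are extended in the same way. Write $\|\cdot\|$ for the supremum norm on $Q$. For a main vertex $c\notin Z$, let $a$ be the nearest vertex of $Z$, at graph distance $i$. If the path from $a$ to $c$ is directed, let $\zeta_c$ be the constant $-(2/3)^i\|\zeta_a\|$. Otherwise let $\zeta_c=0$. The resulting family $\mathcal F$ is $\Gamma$-invariant.

*Norms.* At most $6^{\lceil i/10\rceil}$ directed paths of length $i$ start at a given vertex, and at most that many end there. Also
$$\sum_{i\ge0}6^{\lceil i/10\rceil}(4/9)^i<6.$$
Hence $\sum_{a\in Z}\|\zeta_a\|^2\le9$ for both types, and the sum over all main vertices is at most 54. Each of the $m+1\le8$ coefficients of $\zeta_a$ is bounded by $\|\zeta_a\|$. So $|\zeta|^2\le432<(R/2)^2$.

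*Auxiliary vertices.* Consider (5). If $c\notin Z$, then $\zeta_q\le0$ on $Q$, as there are only three possibilities:

- $a\in Z$, and then $3\zeta_c=-2\|\zeta_a\|$;
- $a\notin Z$ is nearer to $Z$ than $c$, and then $3\zeta_c=2\zeta_a$;
- $a$ is farther from $Z$ than $c$, and then $\zeta_a=0$ and $\zeta_c\le0$.

Suppose that $c\in Z$. For type I, $\zeta_q(x)=2\langle Mx,e\rangle-3<0$. For type II, $\zeta_q=3$ if $c=\tilde t$, and $\zeta_q=0$ otherwise. Each lift of $t$ lies in the core of exactly one member of $\mathcal F$. This proves the lemma at auxiliary vertices.

*Main vertices.* Outside its core, $\zeta$ is nonpositive. This settles the lifts of $t$.

Let $b$ lift a cycle vertex. The type I vector for $(b,e)$ has value 1 at $e$ and negative values elsewhere on $S$. Every type II vector has $\zeta_b\le1/2$ on $Q$ and $\zeta_b(0)\le0$. Finally, suppose that $b$ lifts $s$ and lies in a type II core. Then $\zeta_b(e_1)$ is a positive multiple of some $\xi(M_{i_r}\cdots M_{i_1}e_1)$, and so is nonpositive by hypothesis. ∎

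### Step 3. Adding the point $p$

For $\zeta\in\mathcal F$, define the unit vector
$$n_\zeta=\big(\sqrt{1-|\zeta|^2/R^2},\ \zeta/R\big)\in H'.$$
Any two of these have inner product at least $\frac34-\frac14=\frac12$. Let
$$C=\{h\in H':\langle n_\zeta,h\rangle\le0\text{ for all }\zeta\in\mathcal F\}.$$
This is a closed convex $\Gamma$-invariant cone. For $x\in S$,
$$\operatorname{dist}(v_b(x),C)=u_b(x)/R.\tag{6}$$
This is immediate if $u_b(x)=0$. Otherwise let $\zeta$ be the distinguished vector in Lemma 4. Its half-space gives the lower bound. The upper bound holds because $v_b(x)-(u_b(x)/R)n_\zeta\in C$, by Lemma 4 and the bound on inner products.

The nearest-point projection $\Pi:H'\to C$ is equivariant and 1-Lipschitz, and $|\Pi h|\le|h|$. So $(z,h)\mapsto(z,\Pi h)$ preserves each $P_{ab}$ and induces a 1-Lipschitz retraction of $X_0$ onto
$$B=\{(z,h)\in W:h\in C\}/\Gamma.$$
By uniqueness of geodesics, $B$ is convex. It is also closed and invariant under dilations. Moreover,
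$$\operatorname{dist}([z,h],B)=\operatorname{dist}(h,C).\tag{7}$$
Indeed, the right side is a 1-Lipschitz function on $X_0$ that vanishes on $B$, and the retraction moves $[z,h]$ by at most this amount.

Glue $B\times[0,\infty)$ to $X_0$ along $B\times\{0\}$. The result $X_1$ is CAT(0) by (F3), and contains $X_0$ isometrically. Put $p=(o,R)$.

Let $y\in X_0$, and write $\rho=d(o,y)$, $\Delta=\operatorname{dist}(y,B)$ and $\lambda=\sqrt{\rho^2-\Delta^2}$. Let $a\in B$ be at distance $\tau>0$ from $o$. The ray through $a$ lies in $B$, so $\rho\cos\angle_o(a,y)\le\lambda$. Consequently
$$d(a,y)^2\ge(\tau-\lambda)^2+\Delta^2.$$
Equality holds on the segment, of length $\lambda$, from $o$ to the point of $B$ nearest to $y$. Hence
$$d(p,y)=\min_{\tau\ge0}\Big(\sqrt{R^2+\tau^2}+\sqrt{(\lambda-\tau)^2+\Delta^2}\Big)=\sqrt{(R+\Delta)^2+\lambda^2},$$
the minimum being attained in $[0,\lambda]$. By (6) and (7), the marked points satisfy
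$$d(p,y_b(x))^2=R^2+\rho_b(x)^2+2u_b(x).$$

Let $D^1\in\mathcal K_N$ be the array realized in $X_1$. Let $D^0\in\mathcal K_N$ be the array realized by the marked points and $(o,R)$ in $X_0\times\mathbb R$. Then $\frac12(D^0+D^1)$ is the associated array whose far entries take their largest permitted values.

### Step 4. Adjusting the far entries

Distinct marked points have directions at distance at least $1/201$ in $\Sigma$. Over different vertices this follows from (4). Over the same vertex $b$, (1) shows that the sine of the angle is at least $r_b/(\rho_b(x)\rho_b(x'))\ge1/201$.

Take a far pair $P$, with directions $\sigma,\sigma'$ and radii $\rho,\rho'$. For $0\le\delta\le1/201$, attach to $\Sigma$ an interval of length $\pi-\delta$ joining $\sigma$ to $\sigma'$. The new space is the quotient by $\mathbb Z$ of a chain of copies of $\Sigma$ joined by intervals. The displacement is at least $d_\Sigma(\sigma,\sigma')+\pi-\delta>2\pi$, so the new space is CAT(1) by (F3) and Lemma 2.

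For any other pair of marked directions, a path crossing the interval has length at least $\pi$. Thus, in the new cone, only the squared distance of $P$ changes. It decreases by $2\rho\rho'(1-\cos\delta)$, which takes every value in $[0,1/5]$. Writing $\mathbf 1_P$ for the indicator array of $P$, we obtain
$$D^0-\varepsilon\mathbf 1_P\in\mathcal K_N\qquad(0\le\varepsilon\le1/5).$$

Let $F$ be the number of far pairs. Every associated array has the form
$$\frac12D^1+\frac1{2F}\sum_P\big(D^0-2F\varepsilon_P\mathbf 1_P\big),\qquad0\le\varepsilon_P\le10^{-8}.$$
Since $2F\cdot10^{-8}\le1471^2\cdot10^{-8}<1/5$, it lies in $\mathcal K_N$. This proves Proposition 3. ∎

## 6. Proofs of Theorems A and B and Corollary C

**Proof of Theorem A.** Neary [N] proved that the Post correspondence problem is undecidable for five pairs of words. That is, given words $g_1,h_1,\dots,g_5,h_5$, one cannot decide whether
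$$g_{i_1}\cdots g_{i_r}=h_{i_1}\cdots h_{i_r}$$
for some sequence with $r\ge1$. We may take the alphabet to be $\{1,2\}$. We use a standard matrix encoding; compare [BC].

For a sequence $w=(i_1,\dots,i_r)$, let $\alpha,\beta$ be the two concatenations read as integers in base 3. The concatenations agree exactly when $\alpha=\beta$. Put $\epsilon=1$ if $r=0$ and $\epsilon=0$ otherwise, and set
$$x_w=(\epsilon,\ 1-\epsilon,\ \alpha,\ \beta,\ \alpha^2,\ \alpha\beta,\ \beta^2).$$
Then $x_\varnothing=e_1$. Appending $i$ changes $\alpha$ and $\beta$ by integer affine maps, and the constant 1 is the sum of the first two coordinates. So $x_{wi}=M_ix_w$ for computable integer matrices $M_i$.

The form $\xi(x)=x_2-x_5+2x_6-x_7$ satisfies
$$\xi(x_w)=1-\epsilon-(\alpha-\beta)^2,$$
which is positive exactly when $w$ is a solution. Dividing the $M_i$ and $\xi$ by large positive integers gives a rational system with $k=5$ and $m=7$. It is nonpositive exactly when the Post instance has no solution.

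Here $N=1471$. The near entries and the entries involving $p$ are computable rationals, and we can compute rational far entries in the permitted intervals. Clear denominators to get an integer array $D$. If $\sqrt D$ is not a metric, then $D\notin\mathcal K_N$. Otherwise an algorithm for embeddability would decide whether $D\in\mathcal K_N$. By Proposition 3, this would decide the Post instance.

For $n>1471$, add points $p_1,\dots,p_{n-1471}$, with $D(p_i,p_j)=(i-j)^2$ and $D(p_j,y)=D(p,y)+j^2$ for each original point $y$. Taking a product with $\mathbb R$ shows that this does not affect embeddability. ∎

**Proof of Theorem B.** Since $\mathcal K_{155}$ is a coordinate projection of $\mathcal K_n$, it suffices to treat $n=155$. Take $k=1$ and $m=3$, so that $N=155$. For $\tau\in\mathbb R$ and $0\le\lambda\le2$, put
$$M_1=\frac14\begin{pmatrix}1&0&0\\1-\cos\tau&\cos\tau&\sin\tau\\ \sin\tau&-\sin\tau&\cos\tau\end{pmatrix},\qquad\xi(x)=\frac{x_2-\lambda x_1}2.$$
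Then $M_1^re_1=4^{-r}(1,1-\cos r\tau,\sin r\tau)$. So the system is nonpositive for some $\lambda<2$ exactly when the powers of $e^{i\tau}$ stay bounded away from $-1$. This happens exactly when $e^{i\tau}$ is a root of unity of odd order.

The associated array with the largest far entries depends semialgebraically on $(\cos\tau,\sin\tau,\lambda)$. By Proposition 3, the real parts of the roots of unity of odd order therefore form a set definable in $(\mathbb R,+,\cdot,\mathcal K_{155})$. This set is countably infinite. In an o-minimal structure, every definable subset of $\mathbb R$ is a finite union of points and intervals. ∎

**Proof of Corollary C.** On a finite Euclidean simplicial complex, let $d_j(x,y)$ be the least length of a chain of at most $j$ segments from $x$ to $y$, each contained in a simplex. This is semialgebraic in $x$, $y$ and the edge lengths. If $d_j$ is a metric, it is the intrinsic metric. Conversely, the intrinsic metric of a connected finite complex equals $d_j$ for some $j$ [BH, I.7.27–28].

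Fix an abstract finite complex, an integer $j$ and a rational array $D$. Consider the statement that, for some edge lengths, $d_j$ is a metric that satisfies the CAT(0) midpoint inequality and realizes $D$. This is a first-order statement about the reals, so it is decidable by Tarski's theorem.

Suppose that the corollary were false. Searching over complexes and $j$ would then eventually certify every Post instance that has no solution. Searching for a solution in parallel would decide the Post problem. ∎

## 7. The octahedron comparison

### Stresses

We borrow the language of tensegrity theory [C]. A *stress* on a finite set $V$ is a positive semidefinite symmetric matrix $A$ with zero row sums. Equivalently, $A_{uv}=\langle g_u,g_v\rangle$ for vectors with $\sum g_u=0$. A pair of distinct vertices is a *strut* if $A_{uv}>0$ and a *cable* if $A_{uv}<0$. Struts and cables are the *edges* of $A$.

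Call $A$ *valid* if
$$\sum_{u,v}A_{uv}\,d(f(u),f(v))^2\le0$$
for every map $f$ from $V$ to a CAT(0) space. For maps to Hilbert space, this inequality holds for every stress.

Call a stress on $\{x_0,x_1,y_0,y_1,z_0,z_1\}$ *octahedral* if its entries are nonnegative on $x_0x_1,y_0y_1,z_0z_1$ and nonpositive on the other twelve pairs.

Consider the arrays obtained from Euclidean squared distances by decreasing those three entries and increasing the other twelve. They form a convex cone, which is closed because the octahedron graph is connected. The linear functionals that are nonpositive on this cone are exactly the octahedral stresses. By separation, **it suffices to prove that every octahedral stress is valid.**

We use three rules.

**(R1)** *A stress supported on at most four points, with pairwise disjoint struts, is valid.* This follows from the four-point condition [BH, II.1.11]: every quadrilateral in a CAT(0) space has a planar model with the same side lengths and diagonals at least as long. In particular, $aa^{\mathsf T}$ is valid if $\sum a_u=0$ and $a$ has at most two positive and at most two negative entries.

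**(R2)** *A stress with at most one strut $uv$ is valid.* The function $d(f(u),\cdot)$ gives a model in $\mathbb R$ that preserves this distance and increases no other.

**(R3)** *Let $\mu_u\ge0$. Add a vertex $o$, and put $c_u=\mu_u$ and $c_o=-\sum\mu_u$. If $A+cc^{\mathsf T}$ is valid, then so is $A$.* Place $o$ at the barycenter of the weighted points. Suppressing $f$, the variance inequality [S] says that
$$\sum_u\mu_ud(v,u)^2\ge\sum_u\mu_u\big(d(v,o)^2+d(o,u)^2\big).$$
Multiplying by $\mu_v$ and summing gives $\sum c_uc_vd(u,v)^2\ge0$, which proves the rule.

We also use two standard facts of linear algebra.

*Elimination.* If $g_u\ne0$, put $a_v=A_{uv}/\sqrt{A_{uu}}$. Then $A-aa^{\mathsf T}$ is a stress on $V\setminus\{u\}$. If $u$ has degree at most two, then $aa^{\mathsf T}$ is valid by (R1). Among the remaining off-diagonal entries, only the one between the neighbours of $u$ can change.

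*Extreme rays.* A cone of stresses defined by weak sign constraints on entries is generated by its extreme rays. On an extreme ray of rank $r$, at least $r(r+1)/2-1$ constraints are equalities. Otherwise $A$ could be perturbed in both directions by a nonproportional symmetric matrix whose range lies in that of $A$.

### Rank two, and five points

**Lemma 5.** *Suppose that plane vectors sum to zero and span the plane. Assign directions to any zero vectors. Their Gram matrix is valid if their counterclockwise order is one of the following, with indices modulo 3:*

1. *$a_1,b_1,a_2,b_2,a_3,b_3$, with each angle from $b_i$ to $a_{i+1}$ at least $\pi/2$;*
2. *$a_1,b_1,a_2,a_3,b_3$, with the angles from $a_1$ to $a_2$, from $a_2$ to $a_3$, and from $b_3$ to $a_1$ at least $\pi/2$.*

*Proof.* Validity is a closed condition. So we may perturb to make all vectors nonzero and the three angle inequalities strict. The zero sum is restored by slightly changing the lengths of two independent vectors.

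The angles from $a_i$ to $a_{i+1}$ now lie in $(\pi/2,\pi)$. Choose $\mu_i>0$ with $\mu_i\mu_j=-\langle a_i,a_j\rangle$ for $i\ne j$. Then the vectors $\hat a_i=(a_i,\mu_i)$ form an orthogonal basis of $\mathbb R^3$.

In case 1, $b_i$ is a nonnegative combination of $a_i$ and $-a_{i-1}$. In case 2, the same holds for $b_3$, while $b_1$ is a nonnegative combination of $a_1$ and $a_2$. In both cases, each $b$ has nonpositive inner product with the unused vector $a_l$.

Lift each $b$ to the same combination of the $\hat a_i$. The lift is orthogonal to $\hat a_l$, so its last coordinate is $-\langle b,a_l\rangle/\mu_l\ge0$. Add a vertical vector $\hat o$ to make the sum zero. The new Gram matrix has the form $A+cc^{\mathsf T}$ in (R3).

The coordinate along $\hat a_i$ is positive only at $a_i$ and at most one $b$. It is negative only at $o$ and at most one $b$. So $A+cc^{\mathsf T}$ is a sum of three stresses that are valid by (R1). ∎

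It follows that *every octahedral stress of rank at most two is valid*. If the rank is one, or both vectors of some pair vanish, use (R1). Otherwise the three pairs span circular arcs at mutual angular distance at least $\pi/2$, and case 1 applies.

**Lemma 6.** *A stress on $\{1,\dots,5\}$ whose struts are among $12,23,45$ is valid.*

*Proof.* These stresses are defined by seven sign constraints. Consider an extreme ray. Rank one is covered by (R1).

In rank at least three there are at most five edges, so some nonisolated vertex has degree at most two. Eliminating it does not increase the number of edges. Repeating this proves validity.

In rank two, suppose first that $12$ and $23$ are both struts. Then $g_2$ lies between $g_1$ and $g_3$, whose angle is at least $\pi/2$. The vectors $g_4,g_5$ have nonpositive inner products with both $g_1$ and $g_3$. This is case 2 of Lemma 5.

Otherwise, by (R2) and symmetry, we may assume that the struts are $12$ and $45$. Adding a zero vector as the partner of $g_3$ gives an octahedral stress of rank two. ∎

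### Two segments

**Lemma 7.** *Let $y,z:[0,1]\to X$ be constant-speed geodesics of lengths $\ell_y,\ell_z$, and let $(s_i,t_i)\in[0,1]^2$ for $i=1,2,3$. There are Euclidean segments $\tilde y,\tilde z$ of the same lengths with*
$$|\tilde y(s_i)-\tilde z(t_i)|\le d_i:=d(y(s_i),z(t_i))\qquad(i=1,2,3).$$

*Proof.* By a limiting argument, assume that the $s_i$ are distinct and the $t_i$ are distinct.

Suppose that $t_i$ is a monotone function of $s_i$. After reversing $z$ if necessary, it is increasing. The numbers $c_i=s_i\ell_y-t_i\ell_z$ then satisfy $|c_i-c_j|\le d_i+d_j$, by the triangle inequality. So the intervals $[c_i-d_i,c_i+d_i]$ share a point $c$. Take $\tilde y(s)=s\ell_y$ and $\tilde z(t)=t\ell_z+c$ in $\mathbb R$.

Otherwise, after reversals and relabelling, $s_2<s_3<s_1$ and $t_3<t_2<t_1$. Apply the four-point condition to the quadrilateral $y(s_3),y(s_1),z(t_1),z(t_2)$, and extend two sides of the model affinely to obtain $\tilde y,\tilde z$. The function
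$$F(s,t)=d(y(s),z(t))^2-|\tilde y(s)-\tilde z(t)|^2$$
is convex in each variable. It vanishes at $(s_1,t_1)$ and $(s_3,t_2)$, and is nonpositive at $(s_1,t_2)$ and $(s_3,t_1)$. Convexity gives $F(s_2,t_2)\ge0$ and $F(s_3,t_3)\ge0$. ∎

### Proof of Theorem D

Let $A$ span an extreme ray of the cone of octahedral stresses. We may assume that its rank is at least three, so it has at most ten edges.

If a vertex has degree at most two, eliminate it, or delete it if it is isolated. The remaining stress satisfies the hypothesis of Lemma 6, so $A$ is valid. We may therefore assume that every degree is at least three. There are then at least nine edges, so the rank is exactly three. By (R2), we may assume that there are two or three struts.

**Two struts.** Say $A_{x_0x_1}=0$. Each $x_i$ has at least three cables. So at most two cables join the $y$ pair to the $z$ pair, and if there are two, each $x_i$ has exactly three cables.

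Fix six points in $X$, and let $y,z$ be the geodesics from $y_0$ to $y_1$ and from $z_0$ to $z_1$. Give a cable $uv$ the weight $-A_{uv}$. Write the weights from $x_i$ to $y_0,y_1,z_0,z_1$ as $\alpha(1-s),\alpha s,\beta(1-t),\beta t$, where $\alpha,\beta>0$. By the CAT(0) and triangle inequalities, the weighted sum of the squared lengths of these cables is at least
$$\frac{\alpha\beta}{\alpha+\beta}\,d(y(s),z(t))^2+\alpha s(1-s)\ell_y^2+\beta t(1-t)\ell_z^2.$$
In Hilbert space, equality holds when $x_i$ is the weighted mean of its neighbours.

Thus each $x_i$ contributes one point $(s,t)$ of the unit square, and each cable between the $y$ and $z$ pairs contributes a corner. If there are four contributions, two are corners and the other two lie on the boundary. Two of them then share a coordinate. The CAT(0) inequality merges these two into their weighted mean, adding a multiple of $\ell_y^2$ or $\ell_z^2$, again with equality in Hilbert space. We obtain
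$$-\frac12\sum_{u,v}A_{uv}d(u,v)^2\ \ge\ \sum_{i=1}^3m_i\,d(y(s_i),z(t_i))^2+c\,\ell_y^2+c'\ell_z^2,$$
where $m_i\ge0$ and all parameters depend only on $A$.

For Euclidean segments, equality is attained by suitable $x_0,x_1$, so the right side is nonnegative. By Lemma 7 it is nonnegative in $X$ too. Hence $A$ is valid.

**Three struts.** There are at most seven cables, and each vertex has at least two. So in one pair, say $x_0,x_1$, both vertices have exactly two cables. Their cable neighbourhoods cannot both be $\{y_0,y_1\}$ or both be $\{z_0,z_1\}$, since that would require eight cables.

Up to symmetry, the first three columns below list all remaining possibilities. They are obtained by choosing the two neighbourhoods and then adding at most three cables so that every vertex has at least two. Bracketed cables are optional.

| Cables at $x_0$ go to | Cables at $x_1$ go to | Other cables | $u,v$ | Signs of $w_iw_j$ |
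|---|---|---|---|---|
| $y_0,y_1$ | $z_0,z_1$ | $y_0z_1,\ y_1z_0,\ [y_0z_0]$ | $y_1,z_1$ | $x_0z_0:-,\quad x_1y_0:-$ |
| $y_0,y_1$ | $y_0,z_0$ | $y_0z_1,\ y_1z_1,\ y_1z_0$ | $x_0,z_1$ | $x_1y_1:+,\quad y_0z_0:+$ |
| $y_0,y_1$ | $y_0,z_0$ | $y_0z_1,\ y_1z_1,\ y_0z_0$ | $x_0,z_1$ | $x_1y_1:+,\quad y_1z_0:+,\quad x_1z_0:-$ |
| $y_0,z_0$ | $y_0,z_0$ | $y_1z_0,\ y_1z_1,\ y_0z_1$ | $x_0,y_1$ | $x_1z_1:0$ |
| $y_0,z_0$ | $y_0,z_1$ | $y_1z_0,\ y_1z_1,\ [y_0z_0]$ | $x_0,y_1$ | $x_1z_0:+,\quad y_0z_1:+$ |
| $y_0,z_0$ | $y_1,z_1$ | $y_0z_1,\ y_1z_0,\ [y_0z_0]$ | $y_1,z_1$ | $x_0x_1:+,\quad x_0y_0:-,\quad x_0z_0:-$ |
| $y_0,z_0$ | $y_1,z_1$ | $y_0z_0,\ y_1z_1,\ [y_0z_1]$ | $y_1,z_0$ | $x_1y_0:+,\quad x_0z_1:+$ |

In each row, $u$ and $v$ are nonadjacent and each has exactly two cables. Complete $g_u/|g_u|$ and $g_v/|g_v|$ to an orthonormal basis of $\mathbb R^3$. Taking coordinates gives
$$A=aa^{\mathsf T}+bb^{\mathsf T}+ww^{\mathsf T}.$$
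The vector $a$ is positive at $u$ and its partner, negative at the two cable neighbours of $u$, and zero elsewhere. The same holds for $b$ and $v$. So the first two summands are valid by (R1).

The vector $w$ has sum zero and vanishes at $u$ and $v$. The last column follows from
$$w_iw_j=A_{ij}-a_ia_j-b_ib_j.$$
The signs in the third row are contradictory, so that row does not occur. In every other row, the product of the four remaining entries of $w$ is nonnegative. As their sum is zero, at most two are positive and at most two are negative. Hence $ww^{\mathsf T}$ is valid by (R1), and so is $A$. ∎

## References

[AKP] S. Alexander, V. Kapovitch, A. Petrunin, *Alexandrov meets Kirszbraun*, arXiv:1012.5636v2.

[ANN] A. Andoni, A. Naor, O. Neiman, *Snowflake universality of Wasserstein spaces*, Ann. Sci. Éc. Norm. Supér. 51 (2018), 657–700.

[BC] V. Blondel, V. Canterini, *Undecidable problems for probabilistic automata of fixed dimension*, Theory Comput. Syst. 36 (2003), 231–245.

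[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[C] R. Connelly, *Rigidity and energy*, Invent. Math. 66 (1982), 11–33.

[EMN] A. Eskenazis, M. Mendel, A. Naor, *Nonpositive curvature is not coarsely universal*, Invent. Math. 217 (2019), 833–886.

[G1] M. Gromov, *Metric Structures for Riemannian and Non-Riemannian Spaces*, Birkhäuser, 1999.

[G2] M. Gromov, *CAT(κ)-spaces: construction and concentration*, J. Math. Sci. 119 (2004), 178–200.

[K] T. Kondo, *CAT(0) spaces and expanders*, Math. Z. 271 (2012), 343–355.

[LP1] N. Lebedeva, A. Petrunin, *5-point CAT(0) spaces after Tetsu Toyoda*, Anal. Geom. Metr. Spaces 9 (2021), 160–166.

[LP2] N. Lebedeva, A. Petrunin, *Trees meet octahedron comparison*, arXiv:2212.06445.

[N] T. Neary, *Undecidability in binary tag systems and the Post correspondence problem for five pairs of words*, STACS 2015, LIPIcs 30, 649–661.

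[S] K.-T. Sturm, *Probability measures on metric spaces of nonpositive curvature*, Contemp. Math. 338 (2003), 357–390.

[T1] T. Toyoda, *An intrinsic characterization of five points in a CAT(0) space*, Anal. Geom. Metr. Spaces 8 (2020), 114–165.

[T2] T. Toyoda, *Inequalities on six points in a CAT(0) space*, arXiv:2411.13877.
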